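\documentclass[a4paper]{article}
\usepackage{amsmath,amssymb,amsthm}

\newtheorem{Theorem}{Theorem}[section]
\newtheorem{Proposition}[Theorem]{Proposition}
\newtheorem{Lemma}[Theorem]{Lemma}
\newtheorem{Corollary}[Theorem]{Corollary}
\newtheorem{Definition}[Theorem]{Definition}
\newtheorem{Remark}[Theorem]{Remark}

\DeclareMathOperator{\re}{Re}
\DeclareMathOperator{\im}{Im}
\DeclareMathOperator{\id}{id}
\newcommand{\OO}{\mathcal{O}}
\newcommand{\NN}{\mathcal{N}}
\newcommand{\mm}{\mathfrak{m}}
\newcommand{\ii}{\mathrm{i}}
\newcommand{\db}{\bar\partial}

\title{On the order of flatness of the return map of an elementary polycycle}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

\begin{abstract}
Yeung found a gap in the lower bound on which Ilyashenko's proof of Dulac's theorem depends, and recovered the argument for a special class of alternant polycycles. We prove the sharp form of such a bound for every elementary polycycle of an analytic vector field. If the return map $\Delta$ is not the identity, then $|\Delta(z)-z|=z_j^{\kappa+o(1)}$ for some $\kappa>0$, where $z_j$ is the coordinate of the orbit of $z$ on one of the transversals it crosses. Each of these orders of flatness can occur. In particular, a return map which is a flat perturbation of the identity on every transversal is the identity. No earlier proof of Dulac's theorem is used.
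\end{abstract}

\section{Introduction}

By Dulac's theorem, a planar polynomial vector field has finitely many limit cycles. After compactification and desingularization this becomes a statement about the return map $\Delta$ of an elementary polycycle: unless $\Delta=\id$, its fixed points do not accumulate at the polycycle. Dulac \cite{Dulac} took for granted that $\Delta=\id$ as soon as $\Delta-\id$ is flat. Ilyashenko \cite{I85} showed that this is true for hyperbolic polycycles and false in general. We determine how flat $\Delta-\id$ can be.

\subsection{The source of flatness}

The simplest saddle-node has transit map $E(z)=e^{-1/z}$. For $f(z)=z+z^2$ we have
\[E^{-1}\circ f\circ E(z)-z\sim z^2E(z).\]
This is flat in $z$, but it is of finite order in $E(z)$, the coordinate of the orbit between the two saddle-nodes. In a longer polycycle such contributions may cancel. Moreover, differences of exponents create scales that do not belong to any transversal. We show that these scales never govern the displacement, and that cancellation never produces anything flatter.

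\subsection{Earlier work}

\subsubsection{Ilyashenko's approach}

The proof in \cite{I91} splits a return map into summands of different sizes and needs a lower bound for each nonzero summand. Yeung \cite{Y1,Y2} showed that the argument for this bound uses a closure property of the coefficients which fails, already for simple alternant polycycles. In \cite{Y1} the argument is validated when the equilibria alternate and are all analytically orbitally equivalent to $\dot x=x^2$, $\dot y=-y$.

The closest quantitative result known to us is in \cite{Y3}. It concerns balanced polycycles of depth at most $d$ whose equilibria all have convergent normalizations. If the displacement in the logarithmic chart is eventually below $e^{-\lambda\exp^d(\mu\zeta)}$ for all $\lambda,\mu>0$, then $\Delta=\id$. Non-accumulation in the convergent case goes back to \cite{MoRo}, and further special cases are treated in \cite{PY}. We remove the convergence hypothesis and replace this estimate by the exact order.

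\subsubsection{Other approaches}

\'Ecalle's proof of Dulac's theorem \cite{E} proceeds by accelero-summation of transseries. The recent manuscript \cite{O} establishes a bound on the number of limit cycles of a polynomial field that depends only on the degree. Thus we claim no novelty for non-accumulation itself, although it follows from our proof. The new point is the size of the displacement, which we have not found in these works.

\subsubsection{What we borrow}

Cochains, one-sided normalizations, and the use of Phragm\'en--Lindel\"of one level at a time come from \cite{I91}; see also \cite{PY} and the relative Watson lemma of \cite{MaRa}. Expansions whose coefficients are actual germs of lower level are used in \cite{S,GKS}. Our towers are finite transbases, enlarged as in \cite{vdH}. The manuscript \cite{O} combines finite flags of scales, lateral expansions on nested domains, smooth interpolation and Cauchy corrections in a setting with parameters. Sections \ref{SectTower}--\ref{SectClosure} are a one-variable construction of the same kind. We prove them in full, since we need to know at which level each operation takes place.

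\section{Goals}

Let $\Gamma$ be an elementary polycycle of a real analytic vector field on a surface, considered on a side on which it has a return map. Its equilibria are hyperbolic saddles and isolated saddle-nodes, with no condition on their order or their normalizations.

Take analytic transversals $\Sigma_0,\dots,\Sigma_n=\Sigma_0$, met in this order during one turn, with at most one equilibrium between consecutive ones. Each carries an analytic coordinate which vanishes on $\Gamma$ and is positive on our side. The orbit of $z\in\Sigma_0$ crosses them at
\[z_0=z,\quad z_1(z),\quad\dots,\quad z_n(z)=\Delta(z).\]
All statements concern small $z>0$.

\begin{Theorem}\label{ThmMain}
Either $\Delta=\id$, or $\Delta(z)-z$ has constant nonzero sign and there are $j\in\{0,\dots,n\}$ and $\kappa>0$ such that
\[|\Delta(z)-z|=z_j(z)^{\kappa+o(1)}.\]
\end{Theorem}

Proposition \ref{PropSharp} shows that no transversal can be omitted from this list and that $\kappa$ can be arbitrarily large. The resulting lower bound extends to all analytic relations between the crossings.

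\begin{Theorem}\label{ThmLoj}
Let $h$ be a real analytic germ at $0\in\mathbb R^{n+1}$. Either $h(z_0,\dots,z_n)$ vanishes identically as a function of $z$, or for some $N$
\[|h(z_0,\dots,z_n)|\ge\big(\min_j z_j\big)^N.\]
\end{Theorem}

Dulac's assumption therefore becomes true once the transversal is well chosen.

\begin{Corollary}\label{CorDulac}
If $\Delta\ne\id$, then for some $j$ and $N$ the return map $\Delta_j$ on $\Sigma_j$ satisfies $|\Delta_j(z)-z|\ge z^N$.
\end{Corollary}

\begin{Corollary}\label{CorGraphic}
Let $\Gamma$ be a graphic of an analytic vector field with isolated, not necessarily elementary, equilibria. Suppose it has a return map $\Delta\neq\id$ on an analytic transversal at a regular point. Let $d(z)$ be the least distance to $\Gamma$ along the orbit from $z$ to $\Delta(z)$. Then $|\Delta(z)-z|\ge d(z)^N$ for some $N$.
\end{Corollary}

\begin{Remark}
Take a simple alternant polycycle in the sense of \cite{Y1}, with equilibria $\dot x=x^{k_i+1}$, $\dot y=-y$, the first of which is entered along its hyperbolic separatrix. Theorem \ref{ThmMain} says that a nonzero displacement has modulus $z^{\kappa+o(1)}$ or
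\[\exp\big(-(\kappa+o(1))z^{-\mu_i}\big),\qquad\mu_i=\frac{k_1k_3\cdots k_{2i-1}}{k_2k_4\cdots k_{2i-2}},\]
for some $i$. This covers the counterexample polycycle of \cite{Y1}. The positive result of \cite{Y1} concerns the case where all $k_i=1$.
\end{Remark}

We replace the classes of \cite{I91} by others and make no claim about the original ones. We also claim no uniformity in parameters.

Section \ref{SectLocal} contains the local theory. Section \ref{SectTower} sets up a finite list of levels and their complex domains. Section \ref{SectOrder} defines rings $K_i$ and proves that their elements have leading terms. Section \ref{SectClosure} shows that these rings are stable under the transit maps. The theorems are proved in Section \ref{SectProof} and their sharpness in Section \ref{SectSharp}.

We write $f\asymp g$ if $f=O(g)$ and $g=O(f)$. We write $f=\OO(w)$ if $f$ and \emph{each of its partial derivatives} is $O(w)$. The letters $c,\delta$ in estimates denote small positive constants.

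\section{The transit maps in the logarithmic chart}\label{SectLocal}

Put $\zeta_j=-\ln z_j$, and write all maps in this chart. Moving a transversal along its separatrix changes $\zeta_j$ by a bounded amount, so we may insert convenient transversals. Each step $\zeta_j\mapsto\zeta_{j+1}$ is then of one of four kinds: \emph{regular} (no equilibrium), \emph{hyperbolic}, \emph{exponential} (a saddle-node entered along the hyperbolic separatrix), or \emph{logarithmic} (the reverse of an exponential step).

With $C$ as large as needed, let
\begin{gather*}
Q=\{|\zeta|\ge C,\ \re\zeta\ge|\zeta|^{2/3}\},\qquad S_k=\{\re\zeta\ge C,\ -1\le k\im\zeta\le4\},\\
U_k=S_k\cup\{|k\im\zeta|<\pi/2,\ e^{k\zeta}\in Q\}.
\end{gather*}
A function $\varphi$ has the \emph{Dulac series} $\sum P_\nu(\zeta)e^{-\nu\zeta}$ on a set if there, for every $N$,
\[\varphi-\sum_{\nu\le N}P_\nu(\zeta)e^{-\nu\zeta}=\OO(e^{-N\re\zeta}).\]
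Here the $P_\nu$ are complex polynomials, and the exponents $\nu>0$ form a finite set or tend to infinity.

\begin{Definition}
A function is of \emph{type $\mathcal H$} if it is holomorphic on $Q$ and has a Dulac series there. A function $\varphi$ is of \emph{type $\mathcal S_k$} if it is holomorphic on $U_k$, has a Dulac series there, and comes with a smooth function $\varphi^*$ on $Q$ having the same series and satisfying
\[\varphi^*=\varphi\text{ on }S_k,\qquad\db\varphi^*=\OO\big(\exp(-c|e^{k\zeta}|)\big).\]
\end{Definition}

Both types are stable under $\partial=\partial/\partial\zeta$.

\begin{Lemma}\label{LemLocal}
A regular or hyperbolic step has the form $\alpha\zeta+\beta+\varphi(\zeta)$, with $\alpha>0$, $\beta\in\mathbb R$ and $\varphi$ of type $\mathcal H$.

For suitable transversals, an exponential step has the form $G(e^{k\NN(\zeta)})$. Here $G^{\pm1}-\id\mp\beta$ are of type $\mathcal H$ for some $\beta\in\mathbb R$, the maps $\NN^{\pm1}-\id$ are of type $\mathcal S_k$, and $\im e^{k\NN(\zeta)}\to0$ for real $\zeta\to+\infty$.
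\end{Lemma}

\begin{proof}
The first assertion is Ilyashenko's theorem that these maps are almost regular \cite[\S24]{IY}, combined with Cauchy's estimates.

Up to real analytic orbital equivalence, a saddle-node is
\[\dot\xi=\xi^{k+1},\qquad\dot\eta=-(k+a\xi^k)\eta+\xi^{k+1}R(\xi,\eta),\]
with the hyperbolic sector in $\xi>0$. Put $\xi=e^{-\zeta}$ and
\[\Pi_l=\{\re\zeta>C,\ |k\im\zeta-(l+\tfrac12)\pi|<\pi-\tfrac1{20}\},\qquad l\in\mathbb Z.\]
The sectorial normalization theorem \cite{HKM,MR} gives holomorphic functions $H_l(\zeta,\eta)$ on $\Pi_l\times\{|\eta|<r\}$ with the following properties.
\begin{itemize}
\item $H_l\exp(-e^{k\zeta}-a\zeta)$ is a first integral, and $H_{l+2k}(\zeta+2\pi\ii,\eta)=H_l(\zeta,\eta)$.
\item The $H_l$ have a common asymptotic series $\eta+\sum_{p\ge1}h_p(\eta)\xi^p$, uniformly in $\eta$.
\item $H_{l+1}-H_l=O(\exp(-c|e^{k\zeta}|))$ on $\Pi_l\cap\Pi_{l+1}$.
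\end{itemize}
Use the transversals $\eta=\eta_0$ and $\xi=\xi_0$, with $|\eta_0|$ and $\xi_0$ small, and put
\[\NN_l(\zeta)=\tfrac1k\ln\Big(e^{k\zeta}+a\zeta-\ln\big(H_l(\zeta,\eta_0)/\eta_0\big)\Big).\]
The strips $\Pi_0$ and $\Pi_{-1}$ contain the real half-line. For $l=0,-1$, the function $H_l$ is univalent on the exit transversal. It vanishes at the limit of the exit points, since the first integral tends to zero along the entry points. Equating the first integral at both ends of an orbit shows that the step equals $G_l(e^{k\NN_l})$, where $G_l$ is a biholomorphic germ written in the logarithmic chart.

On the real axis $e^{k\NN_l}=e^{k\zeta}+a\zeta+o(1)$, and the step is real. Hence $G_0$ and $G_{-1}$ have the same real constant term $\beta$. Take $G=G_0$ and $\NN=\NN_0$.

In the region $\re\zeta>|\zeta|^{1/2}$, and on slightly narrower strips, the maps $\NN_l-\id$ have a common Dulac series, uniformly in $l$. Consecutive ones differ by $O(\exp(-c|e^{k\zeta}|))$. The same holds for $\NN_l^{-1}-\id$, by iterating the fixed point equation for the inverse. Glue each family by a $2\pi$-periodic partition of unity in $\im\zeta$ which gives weight one to $l=0$ on $S_k$. This produces the functions $\varphi^*$.

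It remains to continue $\NN_0^{\pm1}$ to $U_k\setminus S_k\subset\Pi_{-1}$. Let $B=G_0^{-1}\circ G_{-1}$, so that $B(w)=w+O(e^{-w})$ for $\re w$ large. Near the real axis,
\[\NN_0=\tfrac1k\ln B(e^{k\NN_{-1}}),\qquad\NN_0^{-1}(\zeta)=\NN_{-1}^{-1}\big(\tfrac1k\ln B^{-1}(e^{k\zeta})\big).\]
Since $e^{k\NN_{-1}}=e^{k\zeta}+O(|\zeta|)$, the right-hand sides are holomorphic on $U_k\setminus S_k$. There they differ from $\NN_{-1}^{\pm1}$ by $\OO(\exp(-|e^{k\zeta}|^{1/2}))$, so they have the same Dulac series.
\end{proof}

Define the depths $d_j$ by $d_0=0$, adding $1$ at an exponential step and subtracting $1$ at a logarithmic step.

\begin{Lemma}\label{LemDepth}
Suppose $j\le j'$ and $d_i\ge d_j$ for $j\le i\le j'$. Then $\zeta_j=O(\zeta_{j'})$. If also $d_{j'}=d_j$, then
\[\zeta_{j'}=\alpha\zeta_j+\beta+O(e^{-\delta\zeta_j})\qquad\text{for some }\alpha>0,\ \beta\in\mathbb R.\]
\end{Lemma}

\begin{proof}
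Relations of the displayed form hold for regular and hyperbolic steps and are stable under composition. By Lemma \ref{LemLocal}, the form also persists when we put an exponential step before such a relation and a logarithmic step after it. This gives the second assertion by induction on $j'-j$. In general the passage from $j$ to $j'$ consists of such pieces and of exponential steps, which gives the first.
\end{proof}

\section{Towers of levels and their domains}\label{SectTower}

We use an auxiliary variable $t=x+\ii y$ and work with germs as $x\to+\infty$. Given complex valued germs $L_1,\dots,L_m$ on the real axis, put
\[\ell_p=|L_p|,\qquad\sigma_p=\ln\ell_p,\qquad\rho_p=\sigma_p'.\]
These three are \emph{always functions of $x$ alone}. Assume $\rho_p>0$ and put
\[D_p=\{x+\ii y:\ |y|\,(\rho_p+x^{-2})\le\pi/2\}.\]
Roughly, this is the region where $\re L_p>0$, reduced by an integrable margin.

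\begin{Definition}
A \emph{cochain of level $i$} is a family $F=(F_{[j]})_{i\le j\le m}$ of smooth functions $F_{[j]}$ on $D_j$, called its sheets. Any two sheets must agree at the points with $y\ge0$ where both are defined, and $F_{[m]}$ must be holomorphic. The common restriction to the real axis is the \emph{trace} of $F$.
\end{Definition}

Operations are performed sheet by sheet. An estimate holds \emph{on $X_i$} if it holds on every sheet $j\ge i$. By forgetting sheets, a cochain of level $i$ is also one of any higher level. Every sheet satisfies the Cauchy--Riemann equation to infinite order on the real axis.

\begin{Definition}
The list $L_1,\dots,L_m$ is a \emph{tower} if the following hold.
\begin{enumerate}
\item[(T1)] $L_1=e^t$.
\item[(T2)] On the real axis, $\im L_p\to0$ and $\ell_p/\ell_{p-1}\to\infty$.
\item[(T3)] For $p\ge2$ there is $s=s(p)<p$ such that $L_p$ is given as a cochain of level $s$ of the form
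\[L_p=\exp\Big(\sum_{q\le s}c_{pq}L_q+c_p+e_p\Big),\]
where $c_{pq},c_p\in\mathbb R$, $c_{ps}>0$, and $e_p=\OO(e^{-x})$ on $X_s$.
\end{enumerate}
\end{Definition}

\begin{Lemma}\label{LemGeom}
Every tower has the following properties. Parts (a) and (b) use only the restrictions of (T1)--(T3) to the real axis. In (b), (c) and (e), $p\ge2$ and $s=s(p)$.
\begin{enumerate}
\item[(a)] For $q<p$ we have $\rho_p-\rho_q\to+\infty$ and $(\ell_q/\ell_p)(\rho_p-\rho_q)=o(x^{-2})$. In particular $D_p\subset D_q$.
\item[(b)] We have $\sigma_p\sim c_{ps}\ell_s$, $\rho_p\sim\sigma_p\rho_s$, $\rho_p'=O(\rho_p^2/\sigma_p)$ and $x^2\rho_p\le\sigma_p^{3/2}$. If $2\le q<p$, then either $s(q)=s$ and $\rho_q\asymp\rho_p$, or $s(q)<s$ and $\rho_q=o(\rho_p)$.
\item[(c)] Let $\lambda=\sum_{q\le s}c_{pq}L_q+c'+e$ be a cochain of level $i\ge s$, with $c'$ real and $e=\OO(e^{-x})$. Suppose $\im e^\lambda$ is bounded on the real axis. Then for each fixed $A$, on the part $|y|\rho_p\le A$ of $X_i$,
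\[\re\lambda=\sigma_p+c'-c_p+o(1),\qquad\im\lambda=y\rho_p+o\big(1/(x^2\rho_p)\big).\]
In particular $|L_p|\sim\ell_p$ there.
\item[(d)] Put $\vartheta_p=\pi/2-|y|\rho_p$. On $X_p$ we have $\re L_p\asymp\ell_p\vartheta_p$, $\re L_p\ge\ell_p^{3/4}$ and $L_p=\OO(\ell_p^2)$. Moreover $\re L_q=o(\re L_p)$ on $X_p$ for $q<p$.
\item[(e)] On $X_s$ we have $\ln|L_p|\sim c_{ps}\re L_s$, and $|L_p/L_q|\to\infty$ for $2\le q<p$.
\end{enumerate}
\end{Lemma}

\begin{proof}
We use induction on $p$, and prove at the same time that
\begin{equation}\label{EqDer}
\partial^\alpha L_p=O(\ell_p\rho_p^{|\alpha|})\quad\text{on }X_p
\end{equation}
for every partial derivative $\partial^\alpha$. For $p=1$, this and (d) are explicit. Let $p\ge2$.

For $q<p$, (T2) and \eqref{EqDer} give $\re L_q\sim\ell_q$ and $(\re L_q)'\sim\ell_q\rho_q$ on the real axis. So (T3) gives $\sigma_p\sim c_{ps}\ell_s$ and $\rho_p\sim c_{ps}\ell_s\rho_s$. For $\lambda$ as in (c), in particular for $\lambda=\ln L_p$, we also get
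\begin{equation}\label{EqLam}
\partial^\alpha\lambda=O(\ell_s\rho_s^{|\alpha|})=O(\sigma_p^{1-|\alpha|}\rho_p^{|\alpha|}),\qquad|\alpha|\ge1.
\end{equation}
Since $x^2\rho_s=o(\ell_s^{1/2})$, part (b) follows.

For $2\le q<p$, write $\ln L_p-\ln L_q$ using (T3). Let $r$ be the largest index at which the coefficient $d$ of $L_r$ is nonzero. By (T2), $r$ exists and $d>0$. Then $\sigma_p-\sigma_q\sim d\ell_r$ and $\rho_p-\rho_q\sim d\ell_r\rho_r$, which gives (a). For $q=1$, (a) follows from (b).

For (c), note that $\im\lambda\to0$ on the real axis, so that $\im\lambda=O(1/\ell_p)$ there. By (b), $\rho_p$ and $\sigma_p$ change only by factors $1+o(1)$ on intervals of length $1/\rho_p$. Hence \eqref{EqLam} gives, for real $h$ with $|h|\le1/\rho_p$,
\[\im\lambda(x)+h\im\lambda'(x)+\tfrac12h^2\im\lambda''(x)=O(\sigma_p^{-2}).\]
Thus $\im\lambda'/\rho_p$ and $\im\lambda''/\rho_p^2$ are $O(\sigma_p^{-2})$. Next, Taylor's formula in $y$ and the Cauchy--Riemann equation on the axis give
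\[\lambda(x+\ii y)=\lambda(x)+\ii y\lambda'(x)-\tfrac12y^2\lambda''(x)+O(\sigma_p^{-2}),\qquad|y|\rho_p\le A.\]
We have $\re\lambda'=\rho_p+O(e^{-x})$ and $\sigma_p^{-2}=o(1/(x^2\rho_p))$. Taking real and imaginary parts proves (c). Together with \eqref{EqLam} this yields \eqref{EqDer}.

On $D_p$ we have $\vartheta_p\ge1/(2x^2\rho_p)$. So (b), (c) and \eqref{EqDer} give the first three claims of (d). Also $\vartheta_q=\vartheta_p+|y|(\rho_p-\rho_q)$, and therefore
\[\frac{\re L_q}{\re L_p}\asymp\frac{\ell_q\vartheta_q}{\ell_p\vartheta_p}\le\frac{\ell_q}{\ell_p}\big(1+\pi x^2(\rho_p-\rho_q)\big)\to0\]
by (a). Finally, (e) follows from (d) at the levels $\le s$, applied to the expressions for $\ln L_p$ and $\ln L_p-\ln L_q$.
\end{proof}

\section{Definition of $K_i$ and existence of leading terms}\label{SectOrder}

\subsection{The rings}

\begin{Definition}
A cochain $F$ of level $i\ge2$ is \emph{admissible} if for $i\le j<m$:
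\begin{enumerate}
\item[(A1)] $\db F_{[j]}=O(\exp(-c|L_{j+1}|))$ on $D_j$, with $L_{j+1}$ evaluated on sheet $j$;
\item[(A2)] for every $N$, $\db F_{[j]}=O(e^{-N\ell_{j+1}})$ on the part $0\le y\rho_{j+1}\le\pi$ of $D_j$.
\end{enumerate}
\end{Definition}

By Lemma \ref{LemGeom}(c) and (e),
\begin{equation}\label{EqAbs}
\ell_j=o(|L_{j+1}|)\quad\text{on }D_j.
\end{equation}
So the estimates (A1) and (A2) survive multiplication by $e^{O(\ell_j)}$.

\begin{Definition}
Fix an integer $b$ with $1\le b<m$. Put $K_i=\mathbb C$ for $i\le b$. For $i>b$, let $K_i$ be the set of admissible cochains $F$ of level $i$ such that for every $N$ there is a finite sum with
\begin{equation}\label{EqExp}
F=\sum_\nu a_\nu e^{-\nu L_i}+\OO(e^{-N\re L_i})\ \text{ on }X_i,\qquad\nu\in\mathbb R,\ a_\nu\in K_{i-1}.
\end{equation}
We call $b$ a \emph{floor} of the tower if $L_p=\exp L_{p-1}$ for $2\le p\le b+1$, and $L_p\in K_{s(p)}$ for $p>b+1$.
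\end{Definition}

From now on our tower has a floor $b$. The following facts follow by induction on $i$ from Lemma \ref{LemGeom}(d) and \eqref{EqAbs}.
\begin{itemize}
\item Each element of $K_i$ is $\OO(e^{C\re L_i})$ on $X_i$ for some $C$. Each element of $K_{i-1}$ is $\OO(e^{\delta\re L_i})$ on $X_i$ for every $\delta>0$.
\item $K_i$ is a ring. It contains $K_{i-1}$ and all $e^{\nu L_q}$ with $b<q\le i$ and $\nu\in\mathbb R$.
\item An admissible cochain of level $i$ lies in $K_i$ if, for every $N$, it differs from an element of $K_i$ by $\OO(e^{-N\re L_i})$.
\end{itemize}
Let $\mm_i$ be the set of sums $\varepsilon_{b+1}+\dots+\varepsilon_i$ with $\varepsilon_q\in K_q$ and $\varepsilon_q=\OO(e^{-\delta\re L_q})$ on $X_q$. Its elements are $\OO(e^{-x})$ on $X_i$.

\begin{Remark}
The obstruction in \cite{Y1} comes from products such as
\[e^{-e^{\zeta/2}}\sum_{q\ge1}e^{-qe^{\zeta/3}}.\]
Here $e^{\zeta/3}$ and $e^{\zeta/2}$ would be two levels of the tower, and the product is a single term of \eqref{EqExp}. Our induction runs over the levels and does not divide and differentiate.
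\end{Remark}

\subsection{Quasianalyticity}

Let $p\ge2$, and let $a_\pm$ be smooth functions of $x$ with $a_\pm\asymp\rho_p$ and $a_\pm'=O(\rho_p^2/\sigma_p)$. Put
\[\Omega=\Big\{x>x_0,\ -\frac\pi{2a_-}<y<\frac\pi{2a_+}\Big\},\qquad\mu(x)=\exp\int_{x_0}^x\frac{2a_+a_-}{a_++a_-}.\]

\begin{Lemma}\label{LemPL}
There is a function $x_*=x_*(x)<x$, depending only on $\Omega$, with $\sigma_p(x)-\sigma_p(x_*)$ bounded and with the following property. Let $F$ be smooth and bounded on $\overline\Omega$, with $F(x)=O(e^{-N\mu(x)})$ on the real axis for every $N$. Suppose $\db F=O(e^{-W(x)})$, where $W/\mu$ eventually increases to infinity. Then
\[F(x)=O(e^{-W(x_*)})\]
on the real axis. If $\db F=0$, then $F=0$.
\end{Lemma}

\begin{proof}
We use the distortion theorems of Ahlfors and Warschawski \cite{W}. They apply to a strip $\phi_-(x)<y<\phi_+(x)$ of width $\theta$ with $\phi_\pm'\to0$ and $\int(\phi_\pm')^2/\theta<\infty$. They say that a conformal map $u$ onto the right half-plane, sending the end $x=+\infty$ to $\infty$, satisfies
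\[\ln|u|=\pi\int^x\frac1\theta+O(1),\qquad\arg u=\frac{\pi}{\theta}\Big(y-\frac{\phi_++\phi_-}2\Big)+o(1).\]
For $\Omega$ the hypotheses hold, since $\phi_\pm'=O(1/\sigma_p)$ and $\int\rho_p\sigma_p^{-2}<\infty$. So $|u|\le C\mu$ on $\Omega$. For large $x$ the real axis is mapped into a sector $|\arg u|\le\pi/2-\delta$, and $\re u\ge\mu/C$ on it.

For $N>0$ put $M_N=\sup_\Omega|e^{Nu}\db F|$, which is finite. The domain $\Omega$ has finite area, because $\rho_p\ge ce^x$. Hence the Cauchy transform of $e^{Nu}\db F$ over $\Omega$ is continuous and bounded by $C'M_N$, with $C'$ independent of $N$.

Subtract this transform from $e^{Nu}F$. The result is holomorphic and $O(e^{N|u|})$. It is bounded on the real axis, and bounded by $\sup|F|+C'M_N$ on $\partial\Omega$. In the variable $u$, each side of the real axis lies, apart from a bounded set, in a sector of opening less than $\pi$. By Phragm\'en--Lindel\"of the function is bounded, and so it is bounded by its boundary values. Thus
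\[|F(x)|\le C''(1+M_N)\,e^{-N\mu(x)/C},\]
with $C''$ independent of $N$. If $\db F=0$, let $N\to\infty$.

Otherwise define $x_*$ by $\mu(x_*)=\mu(x)/(2C^2)$, and take $N=W(x_*)/(C\mu(x_*))$. Then $N|u(t)|$ is at most $W(\re t)$ if $\re t\ge x_*$, and at most $W(x_*)$ if $\re t\le x_*$. So $M_N=O(e^{W(x_*)})$, while $N\mu(x)/C=2W(x_*)$.
\end{proof}

Call a germ on the real axis \emph{$j$-flat} if it is $O(e^{-N\ell_j})$ for every $N$.

\begin{Proposition}\label{PropQA}
Let $F$ be an admissible cochain of level $i\ge2$ which is bounded on $X_i$. If its trace is $i$-flat, then its trace is zero.
\end{Proposition}

\begin{proof}
Suppose the trace is $j$-flat, where $i\le j<m$. We show in two steps that it is $(j+1)$-flat. The hypotheses on $a_\pm$ and on $W/\mu$ in each use of Lemma \ref{LemPL} follow from Lemma \ref{LemGeom}(a) and (b).

\emph{Step 1: the trace is $O(e^{-c\ell_{j+1}})$.} We use the sheet $F_{[j]}$ and (A1).

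If $\rho_j\asymp\rho_{j+1}$, then $|L_{j+1}|\sim\ell_{j+1}$ on $D_j$. Apply Lemma \ref{LemPL} with $a_\pm=\rho_j+x^{-2}$, so that $\mu\asymp\ell_j$, and with $W=c\ell_{j+1}$. The claim follows, because $\ell_{j+1}(x_*)\asymp\ell_{j+1}(x)$.

Otherwise $\rho_j=o(\rho_{j+1})$, and $s=s(j+1)$ satisfies $s(j)<s\le j$. We apply the lemma three times.
\begin{enumerate}
\item Take $a_\pm=\rho_j+x^{-2}$. By Lemma \ref{LemGeom}(d) and (e), $\ln|L_j|=o(\ln|L_{j+1}|)$ on $D_j$. So we may take $W=\ell_j^3$, and the trace is $O(\exp(-c\ell_j^3))$.
\item Take $a_\pm=2\rho_j$, so that $\mu\asymp\ell_j^2$. On this strip $\vartheta_s\ge\pi/4$, and hence
\[\ln|L_{j+1}|\asymp\re L_s\asymp\ell_s\asymp\sigma_{j+1}.\]
So we may take for $W$ a small power of $\ell_{j+1}$. Since $\rho_s\le\rho_j$, we have $\ell_s(x_*)\asymp\ell_s(x)$, that is, $\sigma_{j+1}(x_*)\asymp\sigma_{j+1}(x)$. Thus the trace is $O(\exp(-\ell_{j+1}^{2\gamma}))$ for some $\gamma\in(0,1)$.
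\item Take $a_\pm=\gamma\rho_{j+1}$, so that $\mu\asymp\ell_{j+1}^\gamma$. This strip lies in $D_j$, and $|L_{j+1}|\sim\ell_{j+1}$ on it. The choice $W=c\ell_{j+1}$ gives the claim.
\end{enumerate}

\emph{Step 2: the trace is $(j+1)$-flat.} We use the asymmetric strip with
\[a_-=\rho_{j+1}+x^{-2},\qquad a_+=\tfrac12(\rho_j+\rho_{j+1})+x^{-2}.\]
Its lower half is that of $D_{j+1}$. Its upper half lies in $D_j$ and in $y\rho_{j+1}\le\pi$. The sheets $F_{[j+1]}$ and $F_{[j]}$ agree on the upper half of $D_{j+1}$, so they glue to a smooth bounded function on the strip.

The $\db$ of this function is $O(e^{-N\ell_{j+1}})$ for every $N$. Above the axis this is (A2). Below the axis it follows from (A1) and \eqref{EqAbs} on sheet $j+1$, or from holomorphy if $j+1=m$. Since a harmonic mean is at most the arithmetic mean,
\[\mu=O(\ell_{j+1}^{3/4}\ell_j^{1/4})=o(\ell_{j+1}).\]
By Step 1, Lemma \ref{LemPL} therefore applies with $W=N\ell_{j+1}$, for every $N$. As $x_*$ does not depend on $N$ and $\ell_{j+1}(x_*)\asymp\ell_{j+1}(x)$, the trace is $(j+1)$-flat.

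By induction the trace is $m$-flat. The top sheet is holomorphic, so the last assertion of Lemma \ref{LemPL}, with $a_\pm=\rho_m+x^{-2}$, finishes the proof.
\end{proof}

\subsection{Leading terms}

\begin{Theorem}\label{ThmLead}
An element of $K_i$ with nonzero trace has the same trace as an element
\begin{equation}\label{EqNF}
\gamma\exp\Big(-\sum_{b<q\le i}\nu_qL_q\Big)(1+\varepsilon),\qquad\gamma\in\mathbb C\setminus\{0\},\ \nu_q\in\mathbb R,\ \varepsilon\in\mm_i.
\end{equation}
\end{Theorem}

\begin{proof}
The case $i=b$ is trivial. Let $F\in K_i$ with $i>b$, fix $N$, and write \eqref{EqExp} with distinct exponents. By induction we may replace each $a_\nu$ by $0$ or by an element of the form \eqref{EqNF}. This changes $F$ within $K_i$ and does not change its trace.

Suppose that for some $N$ a term with $\nu<N$ remains. Let $\nu$ be the least such exponent. Write its term as $M(1+\varepsilon')$, where $\varepsilon'\in\mm_{i-1}$ and $M$ is a nonzero constant times an exponential monomial. Then $M^{-1}\in K_i$, and the element
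\[\varepsilon_i=M^{-1}F-1-\varepsilon'\in K_i\]
is $\OO(e^{-\delta\re L_i})$. This gives \eqref{EqNF}.

In the opposite case, for every $N$ the trace of $F$ is that of an element of $K_i$ which is $O(e^{-(N-1)\re L_i})$ on $X_i$. So the trace is $i$-flat, and it is the trace of a bounded element of $K_i$. By Proposition \ref{PropQA} it is zero.
\end{proof}

In particular, every bounded trace of an element of $K_i$ is a constant plus the trace of an element of $\mm_i$. Indeed, let $M$ be a decaying monomial with highest index $r$. Group the terms of $M(1+\varepsilon)$ of level at most $r$ together. This shows that $M(1+\varepsilon)\in\mm_i$.

\section{Closure under the transit maps}\label{SectClosure}

\begin{Definition}
An element $f\in K_i$ is \emph{linear of height $r\le i$} if
\[f=\sum_{b+1<q\le r}\gamma_qL_q+\gamma+\varepsilon,\qquad\gamma_q,\gamma\in\mathbb R,\ \gamma_r>0,\ \varepsilon\in\mm_i.\]
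A germ on the real axis is called linear if it is the trace of a linear element.
\end{Definition}

\subsection{Composition}

\begin{Lemma}\label{LemComp}
Let $f\in K_i$ be linear of height $r$.
\begin{enumerate}
\item[(a)] A holomorphic germ at the origin, evaluated at a tuple of elements of $\mm_i$, lies in $K_i$. Consequently $e^{\nu f}\in K_i$ for real $\nu$.
\item[(b)] If $\varphi$ is of type $\mathcal H$, then $\varphi(f)\in K_i$.
\item[(c)] Let $\varphi$ be of type $\mathcal S_k$. Suppose that on the real axis $\im e^{kf}$ is bounded and $|e^{kf}|\asymp\ell_p$ for some $p$. Define $\varphi(f)$ to be $\varphi^*(f_{[j]})$ on the sheets $j<p$ and $\varphi(f_{[j]})$ on the sheets $j\ge p$. Then $\varphi(f)\in K_i$.
\end{enumerate}
\end{Lemma}

\begin{proof}
\emph{The compositions are admissible cochains.} On $X_i$ we have $\re f\sim\gamma_r\re L_r$ and $f=O(\ell_r)$. So $f$ takes values in $Q$, by Lemma \ref{LemGeom}(d). In (a) and (b), admissibility now follows from the chain rule.

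In (c) we have $k\gamma_q=c_{pq}$ for all $q$, since $kf-\ln L_p$ is bounded on the real axis. Hence $r=s(p)$, $|e^{kf}|\asymp|L_p|$ on $X_i$, and Lemma \ref{LemGeom}(c) applies to $kf$. This has two consequences.
\begin{itemize}
\item On the sheets $j\ge p$ we have $|k\im f|<\pi/2$ and $\re e^{kf}\ge|e^{kf}|^{3/4}$, so $f$ takes values in $U_k$.
\item On every sheet, $f$ takes values in the interior of $S_k$ where $0\le y\rho_p\le\pi$.
\end{itemize}
Thus $\varphi(f)$ is defined, its sheets agree for $y\ge0$, and its top sheet is holomorphic.

In the chain rule for $\db(\varphi(f))$, one term is a bounded multiple of $\db f$. The other occurs only on the sheets $j<p$, where it is $O(\exp(-c|L_p|))$ by \eqref{EqAbs} and Lemma \ref{LemGeom}(e). Since $|L_p|\ge|L_{j+1}|$, we obtain (A1). If $p>j+1$, then $|L_p/L_{j+1}|\to\infty$, which gives (A2). If $p=j+1$, this term vanishes on the region in (A2).

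\emph{The expansions exist.} We argue by induction on $i$, first for (a) and then for (b) and (c). In (a) the induction starts at $i=b$, where there is nothing to prove. In (b) and (c) it starts at $i=r$. There we substitute $f$ in the Dulac series. The terms $P_\nu(f)e^{-\nu f}$ lie in $K_r$ by (a). The remainders are $\OO(e^{-N\re L_r})$ with $N$ as large as we wish, since $\re f\sim\gamma_r\re L_r$ and $f=\OO(\ell_r^2)$.

Now let $i>r$. Write $f=f_0+\varepsilon_i$, with $f_0$ linear in $K_{i-1}$ and $\varepsilon_i=\OO(e^{-\delta\re L_i})$. Because $\re L_r=o(\re L_i)$, we have $e^{k(f_0+\tau\varepsilon_i)}-e^{kf}\to0$ on $X_i$, uniformly for $\tau\in[0,1]$. Hence in (c) the element $f_0$ satisfies the same hypothesis as $f$. In both (b) and (c), the segment from $f_0$ to $f$ stays in the domain of the function used on the given sheet. For any $N$ and sufficiently large $M$, Taylor's formula gives
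\[\varphi(f)=\sum_{l<M}\frac1{l!}(\partial^l\varphi)(f_0)\,\varepsilon_i^l+\OO(e^{-N\re L_i}).\]
Indeed, all derivatives of $\varphi$ and $\varphi^*$ are bounded, and $f_0=\OO(\ell_r^2)$. The Taylor terms containing $\db\varphi^*$ occur only on the sheets $i\le j<p$. There they are $\OO(\exp(-c|L_p|))$, so they are absorbed in the remainder by \eqref{EqAbs}.

The coefficients $(\partial^l\varphi)(f_0)$ lie in $K_{i-1}$ by induction. Hence $\varphi(f)\in K_i$. The same Taylor formula, in several variables and without $\db$-terms, is the induction step for (a).
\end{proof}

\subsection{Enlarging the tower}

\begin{Lemma}\label{LemInsert}
Let the trace of $f\in K_m$ satisfy $\re f\to+\infty$ and $\im f\to0$. After at most one new level $L$, with $|L|=O(|f|)$, has been inserted in the tower, this trace is linear. The floor is unchanged. After renumbering, each old $K_i$ embeds in the corresponding new one, with traces and linear elements preserved.
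\end{Lemma}

\begin{proof}
We first work with traces. Start with $g=f$, and suppose that $g$ is unbounded. By Theorem \ref{ThmLead} and (T3), each ratio $g/L_q$ tends either to a finite limit or, in modulus, to infinity. The latter happens for $q\le b+1$. A finite limit $\gamma_q$ is real, because $\im g\to0$ and $\im L_q\to0$. If some $\gamma_q$ is finite and nonzero, replace $g$ by $g-\gamma_qL_q=o(\ell_q)$ and repeat. This process ends after finitely many steps, and $\im g\to0$ throughout.

If the final $g$ is bounded, then $f$ is linear by Theorem \ref{ThmLead}. Otherwise $|g|$ is comparable with no $\ell_q$, and $g$ is the trace of
\[\gamma\exp\Big(\sum_{b<q\le s}\nu_qL_q\Big)(1+\varepsilon_{b+1}+\dots+\varepsilon_m),\qquad\nu_s>0.\]
The constant $\gamma$ is real since $\im g\to0$. Put
\[L=|\gamma|\exp\Big(\sum_{b<q\le s}\nu_qL_q\Big)(1+\varepsilon_{b+1}+\dots+\varepsilon_s)\in K_s.\]
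Then $g$ is the trace of $\pm L$ plus an element of $\mm_m$. In particular $\im L\to0$ on the real axis. Insert $L$ at its place in the order of growth, say directly after $L_i$. Then $i\ge s>b$.

The new list satisfies (T1)--(T3) on the real axis. By Lemma \ref{LemGeom}(a), the new domain lies in $D_i$. Give each cochain of level at most $i$, including $L$, its new sheet by restricting sheet $i$. The new list is now a tower.

It remains to check that admissibility is preserved. This is clear if $i=m$, so let $i<m$. The new sheet inherits (A1) and (A2) from sheet $i$. On sheet $i$ itself we have $|L_{i+1}/L|\to\infty$, by Lemma \ref{LemGeom}(e) for the new tower. So the old (A1) implies both the new (A1) and the new (A2). Nothing changes on the other sheets. The old expansions \eqref{EqExp} remain valid, so the rings embed as stated and $b$ is still a floor. Finally, the expression obtained for $f$ is linear in the new tower.
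\end{proof}

We can also \emph{lower the floor}. If $b\ge2$ is a floor, then so is $b-1$. Indeed, every $K_i$ only grows under this change, and $L_{b+1}=e^{L_b}$ lies in the new $K_b$.

This lets us take logarithms. Suppose $w\in K_i$ has the form \eqref{EqNF}, with $\gamma>0$ and with trace tending to infinity. Then
\begin{equation}\label{EqLog}
\ln w=-\sum_{b<q\le i}\nu_qL_q+\ln\gamma+\ln(1+\varepsilon).
\end{equation}
By Lemma \ref{LemComp}(a) and Theorem \ref{ThmLead}, this has the trace of a linear element of $K_i$, provided that $\nu_{b+1}=0$ or that the floor is first lowered by one.

\section{Proof of the main results}\label{SectProof}

\subsection{Following the orbit}

Start with the tower $L_p=\exp^p(t)$, $1\le p\le n+3$, with floor $n+1$. Parametrize $\Sigma_0$ by $\zeta_0=L_{n+3}(x)$, which is linear. Suppose that $\zeta_j$ is linear. We show that $\zeta_{j+1}$ is linear after the tower has been enlarged. Since $\zeta_{j+1}$ is real, Lemma \ref{LemInsert} reduces this to showing that it is a trace from $K_m$.

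\emph{Regular or hyperbolic step.} This is Lemma \ref{LemComp}(b).

\emph{Exponential step.} Apply Lemma \ref{LemInsert} to the real germ $e^{k\zeta_j}$, which makes it comparable with some $\ell_p$. By Lemma \ref{LemComp}(c), $v=\NN(\zeta_j)$ is a trace from $K_m$. It is linear, because $v-\zeta_j\to0$. So $w=e^{kv}$ is a trace from $K_m$, and $\im w\to0$ by Lemma \ref{LemLocal}. Make $w$ linear by Lemma \ref{LemInsert}. Then apply Lemma \ref{LemComp}(b) to $\zeta_{j+1}=G(w)$.

\emph{Logarithmic step.} The germ $w=G^{-1}(\zeta_j)=\zeta_j-\beta+o(1)$ is linear, by Lemma \ref{LemComp}(b) and Theorem \ref{ThmLead}. In particular $\im w\to0$ and $|w|\asymp\ell_p$ for some $p$. Lower the floor by one. By \eqref{EqLog}, $v=\frac1k\ln w$ is linear. As $e^{kv}=w$, Lemma \ref{LemComp}(c) applies to $\zeta_{j+1}=\NN^{-1}(v)$.

The floor is lowered at most $n$ times, so it stays positive. Each inserted level is $O(\max_j\zeta_j)$. We have thus obtained one tower in which all the $\zeta_j$, and all the intermediate germs $v$ and $w$, are linear, and for which
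\begin{equation}\label{EqTop}
\ell_m\asymp\max_j\zeta_j.
\end{equation}
We fix this tower for the rest of the section.

\begin{proof}[Proof of Theorem \ref{ThmLoj}]
Each $z_j=e^{-\zeta_j}$ is a trace from $K_m$ tending to zero, hence a trace from $\mm_m$. By Lemma \ref{LemComp}(a), $h(z_0,\dots,z_n)$ is a trace from $K_m$. If it is not zero, Theorem \ref{ThmLead} bounds its modulus below by $e^{-N\ell_m}$ for some $N$. Now use \eqref{EqTop}.
\end{proof}

\subsection{Only the transversals contribute}

\begin{proof}[Proof of Theorem \ref{ThmMain}]
Suppose that $E=z_n-z_0$ is not identically zero. By Theorem \ref{ThmLead} it is eventually nonzero, so it has constant sign. Since $E\to0$, the same theorem gives
\begin{equation}\label{EqOrder}
-\ln|E|\sim\nu\ell_r\qquad\text{for some }r\text{ and some }\nu>0.
\end{equation}
Each $\zeta_j$ is asymptotic to a positive multiple of some $\ell_q$. It therefore suffices to show that $\ell_r\asymp\zeta_j$ for some $j$.

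Assume the contrary. Every index $j$ is then either \emph{low}, meaning $\zeta_j=o(\ell_r)$, or \emph{high}, meaning $\ell_r=o(\zeta_j)$. Since $|E|\le\max(z_0,z_n)$, at least one of $0$ and $n$ is low. Then \eqref{EqOrder} gives $z_n\sim z_0$, so both are low.

Call a germ \emph{reducible} if it is the sum of a trace from $K_{r-1}$ and an $r$-flat germ. We will show that $E$ is reducible. This contradicts \eqref{EqOrder}, because by Theorem \ref{ThmLead} a trace from $K_{r-1}$ is either zero or of modulus $e^{O(\ell_{r-1})}$.

\emph{Operations that preserve reducibility.} Let $f$ be reducible and linear of height less than $r$, and let $g\in K_{r-1}$ approximate it up to an $r$-flat error. By Theorem \ref{ThmLead} we can choose $g$ linear in $K_{r-1}$. For real $\nu'$ the difference $e^{\nu'f}-e^{\nu'g}$ is $r$-flat, as $e^{\nu'f}=e^{O(\ell_{r-1})}$. In particular, if $f$ satisfies the hypothesis of Lemma \ref{LemComp}(c), then so does $g$. The difference $\varphi(f)-\varphi(g)$ is also $r$-flat, as $\varphi'$ is bounded. By Lemma \ref{LemComp} with $i=r-1$, the germs $e^{\nu'f}$ and $\varphi(f)$ are reducible.

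Next, let $w=e^{kv}$ be one of the intermediate germs and suppose that it is reducible. We make no assumption on its height. Choose its approximation $g\in K_{r-1}$ in the form \eqref{EqNF}. Since $\ln g-kv\to0$ and $v$ is linear, the exponent $\nu_{b+1}$ of $g$ is zero. By \eqref{EqLog}, $\ln g\in K_{r-1}$. So $v$ is reducible.

\emph{Passing from one low index to the next.} The germ $\zeta_0$ is one of the $L_q$ with $b+1<q<r$, so it is reducible. Let $j<n$ be low, with $\zeta_j$ reducible. If $j+1$ is low, all germs occurring in this step have height less than $r$. By the above, $\zeta_{j+1}$ is reducible.

If $j+1$ is high, the step is exponential. The germs $v=\NN(\zeta_j)$ and $w=e^{kv}$ are still reducible, since $\zeta_j$ and $v$ have height less than $r$. The depth must return to $d_j$, for otherwise Lemma \ref{LemDepth} would make $n$ high. Let $j'>j$ be the first index with $d_{j'}=d_j$. The step from $j'-1$ to $j'$ is logarithmic; denote its data by $\tilde G,\tilde k,\tilde\NN$. Lemma \ref{LemDepth}, applied from $j+1$ to $j'-1$, gives
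\[\tilde w=\tilde G^{-1}(\zeta_{j'-1})=\alpha w+\beta+O(e^{-\delta\zeta_{j+1}}).\]
The error is $r$-flat because $j+1$ is high. So $\tilde w$ is reducible, and hence so is $\tilde v=(\ln\tilde w)/\tilde k$. Moreover $\tilde v\sim\zeta_{j'}\asymp\zeta_j$. Thus $j'$ is low, $\tilde v$ has height less than $r$, and $\zeta_{j'}=\tilde\NN^{-1}(\tilde v)$ is reducible.

Continuing in this way we reach $n$. So $\zeta_0$ and $\zeta_n$ are reducible and of height less than $r$. Therefore $E=e^{-\zeta_n}-e^{-\zeta_0}$ is reducible, which is the desired contradiction.
\end{proof}

\begin{proof}[Proof of Corollary \ref{CorDulac}]
Apply the construction with each $\Sigma_j$ as starting transversal. By Theorem \ref{ThmLead}, $|\Delta_j(z)-z|/z$ has a limit in $[0,\infty]$. If this limit is nonzero for some $j$, we are done.

Otherwise, follow one orbit for two turns. We have $\zeta_{j+n}\sim\zeta_j$ for all $j$. Choose $j$ such that $\zeta_j$ has the largest order of growth. All logarithmic coordinates in the turn starting at $\Sigma_j$ are then $O(\zeta_j)$. The map $\Delta_j$ is conjugate to $\Delta$, so it is not the identity. Theorem \ref{ThmLoj} gives the bound.
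\end{proof}

\begin{proof}[Proof of Corollary \ref{CorGraphic}]
Finitely many blow-ups turn $\Gamma$ into an elementary polycycle with the same return map \cite[\S24]{IY}. The blow-down is analytic and maps this polycycle into $\Gamma$. Hence $d(z)=O(z_j)$ for every $j$, and Theorem \ref{ThmLoj} applies.
\end{proof}

\section{Every level occurs}\label{SectSharp}

Polycycles with prescribed equilibria and prescribed regular steps can be built by gluing \cite[\S0.3 C]{I91}. Every pattern of steps with $d_n=0$ is realized by a polycycle with $\Delta=\id$. To see this, start at minimal depth and use linear saddles of ratio one. Use the model $\dot x=x^{k+1}$, $\dot y=-y$ for the saddle-nodes, with the same $k$ at an exponential step and at the logarithmic step that undoes it, and glue by the identity.

\begin{Proposition}\label{PropSharp}
Let $\Gamma$ be any elementary polycycle with $\Delta=\id$, and choose $\Sigma_0$ such that all $d_j\ge0$. Fix $j$ and an integer $M\ge2$, and reglue along $\Sigma_j$ by $z\mapsto z+z^M$. The new return map satisfies
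\[\tilde\Delta(z)-z=z\cdot z_j(z)^{M-1+o(1)}.\]
\end{Proposition}

\begin{proof}
Let $P$ be the map $\zeta_0\mapsto\zeta_j$. By Lemma \ref{LemLocal}, the derivative of the step from $i$ to $i+1$ is $\asymp1$ if it is regular or hyperbolic, $\asymp\zeta_{i+1}$ if it is exponential, and $\asymp1/\zeta_i$ if it is logarithmic. By Lemma \ref{LemDepth}, the factor of each logarithmic step cancels, up to a bounded factor, that of the exponential step which it undoes. Each remaining exponential step has $\zeta_{i+1}=O(\zeta_j)$. Hence $\ln P'=O(\ln\zeta_j)$.

In the logarithmic chart the new return map is
\[\zeta_0\mapsto P^{-1}\Big(\zeta_j-\ln\big(1+e^{-(M-1)\zeta_j}\big)\Big).\]
By the mean value theorem this equals $\zeta_0-e^{-(M-1+o(1))\zeta_j}$, which is the claim.
\end{proof}

If $d_j>0$, this displacement is $z_j^{M-1+o(1)}$ and is flat in $z$. If $d_j=0$, it is a power of $z_j$ whose exponent tends to infinity with $M$. So every order of flatness allowed by Theorem \ref{ThmMain} occurs, and the exponent $\kappa$ cannot be bounded in terms of the equilibria.

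\section{Bibliography}

\begingroup
\renewcommand{\section}[2]{}
\endgroup

\end{document}
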